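\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\P{\mathbb P}
\def\O{\mathcal O}\def\N{\mathcal N}\def\A{\mathcal A}\def\B{\mathcal B}
\def\D{\mathcal D}\def\E{\mathcal E}\def\SS{\mathcal S}\def\T{\mathcal T}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{The discrepancies of Nash valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nash attached a divisorial valuation to each maximal family of arcs through the singular locus of a variety. We prove that on an $n$-dimensional complex log pair, with arbitrary singularities, every such valuation has log discrepancy at most $n-1$. The bound is sharp in every dimension. As an application, we determine the Nash valuations of all terminal threefold singularities and of compound Du Val points of any dimension.
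\end{abstract}

\maketitle

\section*{Introduction}

All varieties are defined over $\C$.

Let $X$ be a normal variety of dimension $n$. The arcs through $\Sing X$ form finitely many maximal irreducible families, and each of them defines a divisorial valuation, called a \emph{Nash valuation} \cite{Na95}. The Nash problem asks for a birational description of these valuations. Nash proved that they are essential, i.e., that they appear on every resolution. The converse holds for surfaces \cite{FP12} and for toric varieties \cite{IK03}, but it fails in each dimension $n\ge3$ \cite{IK03,dF13,JK13}.

The minimal model program gives a partial replacement. De Fernex and Docampo \cite{dFD16} showed that the exceptional divisors of a minimal model $Y\to X$ are Nash valuations. These divisors have log discrepancy $A_Y=1$. There are in general further Nash valuations, and they have been located only in special cases. Johnson and Koll\'ar found them for $cA$ singularities \cite{JK13}. For terminal threefolds of type $cA/r$, H.-K.~Chen proved that they are the divisors of log discrepancy at most $2$ over the singular point \cite{Ch19}. Lin formulated the conjecture that the divisors of minimal discrepancy over any terminal threefold singularity are Nash valuations, and proved it in type $cAx/2$ \cite{Li25}. For local complete intersections, an upper bound on the discrepancy can be extracted from \cite{MR18}. To our knowledge, no bound depending only on $n$ was known in general.

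We prove the optimal one. Let $E$ be a Nash valuation with centre $Z\subseteq\Sing X$. Then, for every $\Q$-factorial terminal model $Y\to X$ and every log pair $(X,\Delta)$,
\begin{equation}\label{e:main}
A_Y(E)\le \codim Z-1\qquad\text{and}\qquad A_{X,\Delta}(E)\le\codim Z-1
\end{equation}
(cf.\ Theorem \ref{t:main}). The same holds for the maximal families of arcs through any closed subset of $\Sing X$, for instance through one point. We also show that a divisor over a canonical point is a Nash valuation whenever its log discrepancy exceeds the minimum by less than $1$. The two results together extend Chen's description to all terminal threefolds, which proves Lin's conjecture, and give a similar description for compound Du Val points of any dimension (cf.\ Corollary \ref{c:cDV}).

Shokurov \cite{Sh88} conjectured that the \emph{minimal} log discrepancy at a point is at most $n$, with equality only at smooth points. The inequality was proved for isolated Fano cones by Li and Zhou \cite{LZ25}, using orbifold rational curves, and a proof in general is given by Landi \cite{La26}. Those results produce one divisor of small discrepancy. The bound (\ref{e:main}) applies to every maximal family of arcs, and it is smaller by one. We do not use \cite{LZ25} or \cite{La26}.

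\medskip

The proof is a count of parameters. As in motivic integration \cite{DL99,EMY03}, prescribing the contact of a disc with the exceptional divisors costs as many parameters as the corresponding log discrepancy. We join a general arc of $E$ to a second arc, and we smooth the resulting node to an annulus lying in the smooth locus. Such annuli move in a large family, hence so do the nodal curves. The first branch has little room to move, because its family is maximal. Comparing dimensions gives $A_Y(E)\le n$. If $A_Y(E)>n-1$, the velocities of the nearby discs trivialize the tangent bundle on a finite cover, and this leads to a contradiction.

To construct the annulus we use Z.~Xu's recent theorem on free rational curves in log Fano pairs \cite{Xu26}, together with his method of cancelling contacts one divisorial contraction at a time. This preprint is the only unpublished result on which we rely. Our finite-dimensional spaces of discs are analytic variants of the models of Grinberg--Kazhdan and Drinfeld \cite{GK00,Dr02}; see also \cite{KN15}.

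\medskip

Section \ref{S:Arc} recalls the facts on arc spaces that we need. In Section \ref{S:Rat}, rational curves in exceptional divisors are used to deform germs of curves. In Section \ref{S:Ann}, we introduce spaces of discs and annuli and bound a dimension from below. Section \ref{S:Dim} gives the opposite estimate. The main theorem is proved in Section \ref{S:Main}. Section \ref{S:App} contains applications and two questions.

\section{Arc spaces, Nash divisors and discrepancies}\label{S:Arc}

A \emph{log pair} $(X,\Delta)$ is a normal variety with an effective $\R$-divisor such that $K_X+\Delta$ is $\R$-Cartier. For a prime divisor $E$ on a resolution $\pi:W\to X$, we write
$$A_{X,\Delta}(E)=1+\ord_E\big(K_W-\pi^*(K_X+\Delta)\big),$$
and we omit $\Delta$ if it is zero. The infimum over all $E$ with centre a closed point $x$ is $\mld_x(X,\Delta)$.

Let $X_\infty$ be the arc scheme of $X$. For a closed subset $\Phi\subsetneq X$, let $X_\infty^\Phi$ be the set of arcs with origin in $\Phi$. The closure $\N_E$ of $\pi_\infty(W_\infty^E)$ is irreducible and depends only on $\ord_E$. A regular function $b$ has order $\ord_E(b)$ on the generic arc of $\N_E$, hence order at least $\ord_E(b)$ on every arc of $\N_E$.

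\begin{defi}
We call $E$ a \emph{Nash divisor over $\Phi$} if $\N_E$ is an irreducible component of $X_\infty^\Phi$.
\end{defi}

The classical Nash valuations correspond to $\Phi=\Sing X$. A Nash divisor over $\Phi$ is also a Nash divisor over its own centre.

\begin{lemma}\label{l:basic}
{\rm (i)} If the centre of a divisor $F$ lies in $\Phi$, then $\N_F\subseteq\N_E$ for some Nash divisor $E$ over $\Phi$.

{\rm (ii)} Let $E\subset W$ be a Nash divisor over $\Phi$, and assume that $\pi^{-1}(\Phi)$ is a divisor. Then the generic point of $\N_E$ has an open neighbourhood $U$ in $X_\infty^\Phi$ all of whose arcs lift uniquely to $W$, with origin on $E$.

{\rm (iii)} If $f:Y\to X$ is proper and birational, a Nash divisor over $\Phi$ is a Nash divisor over $f^{-1}(\Phi)$.

{\rm (iv)} Let $K_X$ be $\Q$-Cartier and let $E$ be a Nash divisor over its centre $Z$. For general $z\in Z$, there is a Nash divisor $E'$ over $z$ with $A_X(E')=A_X(E)+\dim Z$.
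\end{lemma}

\begin{proof}
Let $\pi$ be an isomorphism outside a closed set $\Sigma\subsetneq X$, and let $\pi^{-1}(\Phi)$ be a divisor with components $E_l$. An arc not contained in $\Sigma$ lifts uniquely to $W$. So $X_\infty^\Phi$ is covered by $\Sigma_\infty$ and the sets $\N_{E_l}$. No set $\N_F$ is contained in $\Sigma_\infty$, and (i) follows. For (ii), remove from $X_\infty^\Phi$ the set $\Sigma_\infty$ and all $\N_{E_l}$ with $E_l\ne E$. Statement (iii) holds because $f_\infty$ is continuous, and the generic arc of $\N_E$ has only one preimage.

For (iv), take $\Phi=Z$ and let $\pi$ be a log resolution. For general $z$, the open subset $U\cap X_\infty^z$ of $X_\infty^z$ is nonempty. It is covered by the closures of the sets $\pi_\infty(W_\infty^G)$, where $G$ runs through the components of the fibre of $E$ over $z$. Hence one of these closures is a component of $X^z_\infty$. It equals $\N_{E'}$, where $E'$ is obtained by blowing up $G$. Since $G$ has codimension $1+\dim Z$ and lies on no other exceptional divisor, $A_X(E')=A_X(E)+\dim Z$.
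\end{proof}

\section{Rational curves in exceptional divisors}\label{S:Rat}

Until the proof of Theorem \ref{t:main}, we use the following notation. The variety $Y$ is affine, $\Q$-factorial and terminal of dimension $n$, the point $y\in Y$ is singular, and $\omega$ is a generator of $\O_Y(rK_Y)$. We fix a Nash divisor $E$ over $y$ and a projective log resolution $\pi:W\to Y$ such that $\pi^{-1}(y)$ is a divisor containing $E$. The exceptional locus is a divisor $D=E_1+\dots+E_q$. We set
$$\Sigma:=\pi(D)\supseteq\Sing Y,\qquad A_l:=A_Y(E_l)>1.$$
If a map $f$ from a smooth curve to $Y$ sends no component into $\Sigma$, its lift to $W$ is denoted by $\tilde f$.

We have $K_W+D\equiv_Y\sum A_lE_l$. So a $(K_W+D)$-minimal model program over $Y$ is also one for the klt pair $(W,\sum(1-\epsilon A_l)E_l)$. By \cite{BCHM} we can choose one which terminates, and by the negativity lemma it contracts every $E_l$. We number the divisors in the order in which they are contracted.

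\begin{defi}
Given positive integers $d_{i+1},\dots,d_q$, we say that $f$ has \emph{level $i$} if, at every point of $\tilde f^{-1}(D)$, the lift $\tilde f$ meets exactly one divisor $E_l$, one has $l>i$, and the order of contact is divisible by $d_l$.
\end{defi}

Thus level $q$ means that $f$ avoids $\Sigma$. The goal of this section is the following statement.

\begin{prop}\label{p:germs}
There are integers $d_1,\dots,d_q\ge2$ and dense Zariski open sets $E_i^\circ\subseteq E_i$ with the following property. Let $\gamma:(\C,0)\to W$ be a holomorphic germ with $\gamma(0)\in E_i^\circ$.

{\rm (a)} If $\gamma$ has order $d_i$ along $E_i$, there is a holomorphic germ $F(t,\sigma)$ with values in $Y$ such that $F(t,0)=\pi\gamma(t)$, and $F(\cdot,\sigma)$ has level $i$ for small $\sigma\neq0$.

{\rm (b)} If $\gamma$ is transversal to $E_i$, there is a holomorphic germ $F:\{uv=\sigma^{d_i}\}\to Y$ such that $F(u,0,0)=\pi\gamma(u)$, the branch $F(0,v,0)$ is not contained in $\Sigma$, and the fibre over a small $\sigma\ne0$ has level $i$.
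\end{prop}

We need Xu's theorem. A nonconstant map from $\P^1$ to a smooth stack is \emph{free} if it pulls back the tangent bundle to a globally generated bundle.

\begin{thm}[{\cite[Theorem 3.1]{Xu26}}]\label{t:Xu}
Let $(G,\Gamma)$ be a projective dlt pair of positive dimension, with $\Gamma=\sum(1-1/r_k)\Gamma_k+\sum B_j$. Assume that $-(K_G+\Gamma)$ is nef and big and that $\sum B_j$ is $\Q$-Cartier. Over the simple normal crossing locus of the pair, take the root stack of order $r_k$ along $\Gamma_k$ and of arbitrary order $m_j$ along $B_j$. This stack contains a free curve $\P^1$ avoiding any given closed subset of codimension at least two.
\end{thm}

\begin{lemma}\label{l:formal}
Let $\E$ be a smooth divisor in a smooth Deligne--Mumford stack $\SS$. Let $g:\P^1\to\E$ be free, with $g^*\O(\E)=\O(-\delta)$ and $\delta\ge1$. Let $\gamma$ be an arc in $\SS$ transversal to $\E$ at $g(0)$. Denote by $R$ the zero section and by $L$ the fibre over $0$ in the total space of $\O(-\delta)$. Then there is a map $G$ from the formal neighbourhood of $R$ to $\SS$ with $G|_R=g$, $G|_L=\gamma$ and $G^*\E=R$.
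\end{lemma}

\begin{proof}
Suppose that $G$ is defined on $jR$, $j\ge1$, and agrees there with $\gamma$. Gluing it to $\gamma$, we get a map on $jR\cup(L\cap(j+1)R)$. The ideal of this scheme in $(j+1)R$ is $\O_R(-jR-L)=\O(j\delta-1)$. The obstruction to extending the map to $(j+1)R$ lies in $H^1(\P^1,g^*T_\SS(j\delta-1))$. This group vanishes, because all summands of $g^*T_\SS$ have degree at least $-\delta$.

In the limit, $G^*\E=R+R'$ with $R'$ effective of degree zero on $R$. Since $\gamma$ is transversal, $R'$ misses the point $R\cap L$. Hence $R'=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:germs}]
We argue by descending induction on $i$, so $d_{i+1},\dots,d_q$ are already chosen.

\emph{Step 1: a free curve.} Here we follow \cite{Xu26}. Let $Y_i$ be the model on which $E_i$ is about to be contracted. The pair $(Y_i,E_i+\dots+E_q)$ is $\Q$-factorial and dlt. At a general point of a prime divisor of $E_i$, either $Y_i$ is smooth and the boundary has normal crossings, or the transversal surface pair is $(\C^2,\text{line})/\mu_{e}$, with $\mu_e$ acting freely off the origin. In the second case no other $E_l$ passes through the point, and the different has coefficient $1-1/e$; see \cite[Chapters 3 and 4]{Ko13} and \cite[\S9]{GKKP}.

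Consequently there is an open set $V\subseteq Y_i$, with $E_i\smallsetminus V$ of codimension at least two in $E_i$, which has only these local forms along $E_i$. We may also assume that $V\smallsetminus E_i$ is an open subset of $W$ on which the divisors $E_l$, $l>i$, are disjoint. Indeed, the locus where this fails has codimension at least two in $Y_i$, and we remove its components that are not contained in $E_i$.

Take the canonical smooth stack of $V$, and then its root stack of order $d_l$ along each $E_l$, $l>i$. Call the result $\SS$, and let $\E\subset\SS$ be the smooth divisor over $E_i$. By adjunction, a general connected fibre of the contraction of $E_i$ is a dlt log Fano pair as in Theorem \ref{t:Xu}; its reduced boundary is cut out by $\sum_{l>i}E_l$. Outside codimension two, the corresponding fibre of $\E$ is the root stack of that theorem, and its normal bundle in $\E$ is trivial. So we obtain a free curve $g:\P^1\to\E$.

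Since $E_i$ is negative on the contracted ray, $g^*\O(\E)=\O(-d_i)$ for an integer $d_i\ge1$. After composing $g$ with a double cover, $d_i\ge2$. The deformations of $g$ send $0$ to every point of a dense open set $E_i^\circ$. We shrink $E_i^\circ$ so that it misses the other $E_l$ and so that $\SS$ and $W$ are isomorphic near it.

\emph{Step 2: a formal surface.} In case (b), apply Lemma \ref{l:formal} with $\delta=d_i$. In case (a), first take the $d_i$-th root of $\SS$ along $\E$. Then $\gamma$ lifts to a transversal arc, $g$ lifts with normal bundle $\O(-1)$, and we apply the lemma with $\delta=1$.

Put $B=\C\{a,b\}$ and $B_0=B^{\mu_\delta}$, where $\mu_\delta$ acts by scalars. The functions on the formal neighbourhood of $R$ form the ring $\hat B_0$. So we get a map $\hat F:\Spec\hat B_0\to Y$ with $\hat F(a,0)=\pi\gamma(a^\delta)$. By Grothendieck's existence theorem, $G$ defines a lift of $\hat F$ from the blow-up of the closed point to $V$. Since $G^*\E=R$, the punctured spectrum maps to $V\smallsetminus E_i$. Each of its prime divisors therefore meets at most one $E_l$, one has $l>i$, and the order is divisible by $d_l$.

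\emph{Step 3: convergence.} Choose an effective divisor $H$ with support $D$ such that $-H$ is sufficiently $\pi$-ample. Set $\mathfrak a_0=\pi_*\O(-H)$ and $\mathfrak a_l=\pi_*\O(-H-E_l)$. These ideals have zero set $\Sigma$, and the order of a curve along $E_l$ is $\ord\mathfrak a_l-\ord\mathfrak a_0$. Let $\beta_j$ run through their generators. In $\hat B$ we have either $\beta_j(\hat F)=0$ or
$$\beta_j(\hat F)=\varepsilon_j\prod_k g_k^{e_{jk}},$$
where the $\varepsilon_j$ are units and the $g_k$ are pairwise coprime irreducible series.

These identities, the equations of $Y$, and the condition $\hat F(a,0)=\pi\gamma(a^\delta)$ form a finite polynomial system over $B_0$, because $B$ is a finite $B_0$-module. By Artin's approximation theorem \cite{Ar68}, it has convergent solutions agreeing with the formal one to any given order. For a high order, the $\varepsilon_j$ are still units and the $g_k$ are still pairwise coprime. At a point other than the origin at most one $g_k$ vanishes. The orders of a curve along the $E_l$ at such a point are those found for the formal divisor $g_k=0$, multiplied by the order of $g_k$ on the curve. Hence every curve in the punctured germ which is not mapped into $\Sigma$ has level $i$.

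For $\delta=1$ this proves (a), with $(t,\sigma)=(a,b)$. For $\delta=d:=d_i$, replace $a$ by $a+cb$ with $c$ general, so that the line $a=0$ is not mapped into $\Sigma$. We get (b) by composing with the map from $\{uv=\sigma^d\}$ to $\C^2/\mu_d$ given by
$$a^d=u,\qquad a^{d-j}b^j=\sigma^{d-j}v^{j-1}\quad(1\le j\le d).\qedhere$$
\end{proof}

\section{Spaces of discs and annuli}\label{S:Ann}

Let $U\subseteq Y_\infty^y$ be as in Lemma \ref{l:basic}(ii). Choose a nonzero function $\beta$ vanishing on $\Sigma$, and shrink $U$ so that
\begin{equation}\label{e:beta}
\beta\text{ has order exactly }\ord_E(\beta)\text{ on every arc of }U.
\end{equation}
The preimage of $U$ in $W_\infty^E$ is open and nonempty. So it contains a holomorphic germ transversal to $E$ at a point of $E^\circ$. Let $F$ be given by Proposition \ref{p:germs}(b). Its central fibre is a nodal curve $f_0=(f_1,f_2)$, with $f_1\in U$.

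Embed $Y$ in an affine space and let $\rho=(y_1,\dots,y_n):Y\to\C^n$ be a general linear projection. Choose a function $h_0$ which vanishes on $\Sigma$ and wherever $\rho$ is not \'etale, but vanishes identically on neither $f_1$ nor $f_2$. Replacing $h_0$ by a power, we may assume that the vector fields $h_0\,\partial/\partial y_j$ are regular on $W$. We put $h:=h_0^2$, and we define $J\in\O(Y)$ by
$$(dy_1\wedge\dots\wedge dy_n)^{\otimes r}=J\omega .$$

\begin{lemma}\label{l:theta}
There is a holomorphic map $\Theta$ from a neighbourhood of $Y\times\{0\}$ in $Y\times\C^n$ to $Y$ such that
$$\Theta(z,0)=z,\qquad \rho\,\Theta(z,c)=\rho(z)+h(z)c,$$
and $h\circ\Theta$ is $h$ times a unit. If $f$ is a curve and $c$ is a small holomorphic function on it, the lifts of $f$ and $\Theta(f,c)$ meet each $E_l$ at the same points and with the same orders.
\end{lemma}

\begin{proof}
The vector field $\xi=h\sum c_j\,\partial/\partial y_j$ on $W$ vanishes on $D$, and $\xi(h)/h$ is regular. On $W\times\C$, consider the field $\mu\xi-\mu^2(\xi(h)/h)\,\partial/\partial\mu$. It preserves the function $\mu h$, and along its trajectory from $(z,1)$ the derivative of $\rho$ is the constant $h(z)c$. Let $\Theta(z,c)$ be the image in $Y$ of the point reached at time $1$. This map descends from $W$ to $Y$ because $Y$ is normal and affine. The flow preserves each $E_l\times\C$ and does not move the points of $D$, whence the last assertion.
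\end{proof}

Let $\varphi_0$ be a Taylor polynomial of $\rho f_0$ of high order. The function $(\varphi_0-\rho f_0)/h(f_0)$ vanishes to high order on both branches, so it has the form $c=c_1(u)+c_2(v)$. We replace $F$ by $\Theta(F,c)$. This keeps $f_1$ in $U$ and keeps the level of the general fibre, and now $\rho f_0=\varphi_0$ is polynomial. Set
$$\nu:=\ord h(f_1)+\ord h(f_2),\qquad \kappa_j:=\tfrac1r\ord J(f_j)\quad(j=1,2).$$
Fix $m\ge\max(\deg\varphi_0,\nu+1)$. Let $P$ be the space of $\C^n$-valued polynomials of degree at most $m$ in one variable, and let $P'$ be the space of sums $\varphi_1(u)+\varphi_2(v)$ with $\varphi_j\in P$. We write $\ell:=\dim P$, so that $\dim P'=2\ell-n$.

Choose $\epsilon>0$ such that $f_0$ is defined for $|u|,|v|\le\epsilon$ and $h(f_0)$ vanishes only at the node. Put
$$C_s:=\{uv=s,\ |u|\le\epsilon,\ |v|\le\epsilon\}.$$
The map $\rho$ is \'etale along the images of the two boundary circles of $C_0$. So, for $(\varphi,s)\in P'\times\C$ near $(\varphi_0,0)$, the map $\varphi|_{C_s}$ has a unique lift to $Y$ close to $f_0$ near each boundary circle. Write these lifts as Laurent series $\sum a_ku^k$ and $\sum b_kv^k$. Their vector coefficients are holomorphic in $(\varphi,s)$. The two lifts extend to a holomorphic map $C_s\to Y$ if and only if
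$$a_{-k}=s^kb_k\quad\text{and}\quad b_{-k}=s^ka_k\qquad\text{for all }k\ge0 .$$
These equations define an analytic set $\A$ in a neighbourhood of $(\varphi_0,0)$. We identify its points with the corresponding maps.

In the same way, the vanishing of all negative Laurent coefficients defines analytic sets $\D_1,\D_2\subset P$ of discs close to $f_1,f_2$. They have evaluation maps $\ev:f\mapsto f(0)$, and
$$\A\cap\{s=0\}=\D_1\times_Y\D_2 .$$
By the argument principle, the functions $h$ and $J$ have respectively $\nu$ and $r(\kappa_1+\kappa_2)$ zeros on each member of $\A$. On each member of $\D_j$, the function $h$ has at most $\nu$ zeros and $J$ has $r\kappa_j$ zeros.

The next lemma says that local deformations at the zeros of $h$ can be realized independently in $\A$.

\begin{lemma}\label{l:glue}
Let $f\in\A$ lie over $s_0$, where $s_0\ne0$ or $f=f_0$. Let $T$ be a germ of manifold and $s:T\to\C$ a function with $s(0)=s_0$. For each zero $x$ of $h(f)$, let $F_x$ be an extension of $f$ to the germ at $x$ of the family $\{uv=s(\tau)\}$ over $T$.

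Then there is a submanifold germ $I\subset T\times P'$ at $(0,\rho f)$, of codimension $n\nu$ and smooth over $T$, such that $(\tau,\varphi)\mapsto(\varphi,s(\tau))$ maps $I$ into $\A$. Near $x$, the resulting maps equal $\Theta(F_x,c_x)$, where $c_x$ is holomorphic and vanishes over the base point. Away from the points $x$ they avoid $\{h=0\}$.
\end{lemma}

\begin{proof}
The zero schemes of the functions $h(F_x)$ form a space $Q$ which is finite and flat of degree $\nu$ over $T$. Since $m\ge\nu$, the restriction maps $P'\to\O(Q_\tau)^n$ are surjective. Define $I$ by the condition that $\varphi$ and the $\rho F_x$ have the same restriction to $Q_\tau$. Over $I$ we can write $\varphi=\rho F_x+h(F_x)c_x$, so $\Theta(F_x,c_x)$ lifts $\varphi$ near $x$. Outside small neighbourhoods of the points $x$, the map $\rho$ is \'etale along $f$, and $\varphi$ has a unique lift close to $f$. By this uniqueness the lifts glue.
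\end{proof}

\begin{thm}\label{t:lower}
The dimension of $\D_1\times_Y\D_2$ at $f_0$ is at least $2\ell-n-\kappa_1-\kappa_2$.
\end{thm}

\begin{proof}
We first show that $f_0$ is a limit of members of $\A$ with $s\neq0$ which avoid $\Sigma$. Write $E=E_{i_0}$. Lemma \ref{l:glue}, applied to $F$, shows that $f_0$ is a limit of members with $s\ne0$ of level $i_0$.

Let $f$ be a member with $s\ne0$ of level $i-1$. At a point of contact with $E_i$, a local equation of $E_i$ pulls back to a unit times $t^{ed_i}$. In local coordinates on $W$, replace $t^{ed_i}$ by $\prod_{k=1}^e(t-t_k)^{d_i}$ and translate the other coordinates. We use the constant deformation at the other zeros of $h(f)$. By Lemmas \ref{l:theta} and \ref{l:glue}, $f$ is a limit of members of level $i-1$ which meet $E_i$ only in $E_i^\circ$, with order exactly $d_i$. By Proposition \ref{p:germs}(a) and the same lemmas, each of these is a limit of members of level $i$. The claim follows by induction on $i$.

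Now let $f$ be a member with $s\ne0$ which avoids $\Sigma$, and put $\kappa=\kappa_1+\kappa_2$. The differential of $\rho$ gives inclusions
$$h(f)\O^n\subseteq f^*T_Y\subseteq\O^n,$$
of colengths $n\nu-\kappa$ and $\kappa$. As $Y$ is smooth along $f$, we can choose local deformations $F_x$ with $n\nu-\kappa$ parameters whose derivatives form a basis of $f^*T_Y/h(f)\O^n$. We add $s$ as a further parameter. The manifold $I$ of Lemma \ref{l:glue} then has dimension $1+\dim P'-\kappa$.

The map $I\to P'\times\C$ is an immersion. Indeed, if $\dot s=0$, then $\dot\varphi=\rho_*\dot F_x+h(f)\dot c_x$, so $\dot\varphi=0$ forces $\dot\tau=0$. Hence $\dim_f\A\ge1+2\ell-n-\kappa$. By semicontinuity the same inequality holds at $f_0$. It remains to impose the single equation $s=0$.
\end{proof}

\section{The dimension of a family of discs}\label{S:Dim}

For a disc $f\in\D_j$ with coordinate $t$, we set
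$$A_f(t):=\sum_lA_l\,\ord_t\tilde f^*E_l .$$
This number is zero if $f(t)\notin\Sigma$, and it exceeds $1$ otherwise. For a connected locally closed submanifold $\B$ of $P$ contained in $\D_j$, we define its \emph{defect} by
$$\alpha(\B):=\ell-\kappa_j-\dim\B .$$

\begin{lemma}\label{l:upper}
For general $f\in\B$, one has
$$\alpha(\B)\ \ge\ A_f(0)+\sum_{t\ne0,\ f(t)\in\Sigma}\big(A_f(t)-1\big)\ \ge\ 0 .$$
If $\alpha(\B)<1$, then $\ev:\B\to Y$ has rank $n$ at a general point.
\end{lemma}

\begin{proof}
The universal disc over $\B$ lifts meromorphically to $W$. The indeterminacy locus has codimension at least two and lies in $\{h=0\}$, which is finite over $\B$. So the lift is holomorphic over a neighbourhood of a general $f$. There we may assume that the preimage of $D$ is a disjoint union of graphs $t=t_k$, where each function $t_k$ on $\B$ is identically zero or nowhere zero.

Let $\Lambda:=\tilde f^*T_W(-\log D)$, embedded in $\O^n$ by the differential of $\rho$. It contains $h(f)\O^n$. As a section of $\O(r(K_W+D))$, the form $\pi^*\omega$ has divisor $r\sum A_lE_l$. Hence the colength of $\Lambda$ at a point $t$ is $\frac1r\ord_tJ(f)+A_f(t)$, and its total colength is $\kappa_j+\sum_tA_f(t)$.

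Let $\dot\varphi\in P$ be tangent to $\B$ at $f$. Away from the points $t_k$, it is a section of $\Lambda$. Near $t_k$, the equation of each $E_l$ pulls back to a unit times a power of $t-t_k$. Thus $\dot\varphi+\dot t_k\,\partial_t\varphi$ is a section of $\Lambda$. The term $\dot t_k$ removes at most one condition, and it removes none if $t_k\equiv0$. These conditions are independent on $P$, because $P$ surjects onto $\O^n/t\,h(f)\O^n$. This proves the inequality.

If $\alpha(\B)<1$, then $A_f(0)=0$, so $f(0)\notin\Sigma$. Were the rank of $\ev$ smaller than $n$, the value of $\dot\varphi$ in $T_{f(0)}Y$ would satisfy one more independent condition, giving $\alpha(\B)\ge1$.
\end{proof}

\begin{prop}\label{p:count}
One has $A_Y(E)\le n$. If $A_Y(E)>n-1$, the germ $(\D_1,f_1)$ has an irreducible component $\B$ such that:

{\rm (B1)} $\dim\B=\ell-\kappa_1$, and the general member of $\B$ avoids $\Sigma$;

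{\rm (B2)} the fibre of $\ev:\B\to Y$ over $y$ has dimension $\dim\B-n$.
\end{prop}

\begin{proof}
The discs $f\in\D_1$ close to $f_1$ with $f(0)=y$ define arcs in $U$. Their lifts meet $E$ at $t=0$, so $A_f(0)\ge A_Y(E)$. By Lemma \ref{l:upper},
\begin{equation}\label{e:fibre}
\dim_{f_1}\big(\D_1\cap\ev^{-1}(y)\big)\le\ell-\kappa_1-A_Y(E).
\end{equation}
Let $\mathcal M$ be a component of maximal dimension of the germ of $\D_1\times_Y\D_2$ at $f_0$. The fibre of $\mathcal M\to\D_2$ through $f_0$ is bounded by (\ref{e:fibre}), and hence so are the nearby fibres. By Theorem \ref{t:lower}, this projection has generic rank at least $\ell-\kappa_2-n+A_Y(E)$. So a small neighbourhood of a general point of $\mathcal M$ maps onto a submanifold $\B_2\subseteq\D_2$ with
$$0\le\alpha(\B_2)\le n-A_Y(E).$$

Assume that $A_Y(E)>n-1$. Then $\ev$ has generic rank $n$ on $\B_2$, so its general fibres there have dimension at most $\ell-\kappa_2-n$. The local fibres of $\mathcal M\to\D_1$ embed in these fibres. Hence this second projection has generic rank at least $\ell-\kappa_1$. Therefore $(\D_1,f_1)$ has a component $\B$ of dimension at least $\ell-\kappa_1$, and Lemma \ref{l:upper} gives (B1). By (\ref{e:fibre}), the fibre of $\B$ over $y$ has dimension less than $\dim\B-n+1$. It has dimension at least $\dim\B-n$, whence (B2).
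\end{proof}

\section{The bound for Nash valuations}\label{S:Main}

We can now state our main result.

\begin{thm}\label{t:main}
Let $X$ be a normal variety and $E$ a Nash divisor over a closed subset of $X$. Assume that the centre $Z$ of $E$ lies in $\Sing X$.

{\rm (i)} If $Y\to X$ is projective and birational, with $Y$ $\Q$-factorial and terminal, then $A_Y(E)\le\codim Z-1$.

{\rm (ii)} For every log pair $(X,\Delta)$, one has $A_{X,\Delta}(E)\le\codim Z-1$.
\end{thm}

\begin{ex}
The blow-up of the vertex of an $n$-dimensional cone over a smooth quadric is a Nash divisor of log discrepancy $n-1$. So the bound is sharp. It fails for essential divisors: for odd $k\ge5$, the threefold $xy=z^2-u^k$ has an essential divisor of log discrepancy $3$, see \cite{JK13}.
\end{ex}

The theorem will follow from three lemmas, in which we keep the notation of Sections \ref{S:Rat}--\ref{S:Dim}. We view $\omega$ as a function of $n$ tangent vectors at smooth points of $Y$.

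\begin{lemma}\label{l:frame}
Assume that $\B$ satisfies {\rm (B1)} and {\rm (B2)}. Then there is a finite surjective map of normal analytic germs $\hat Y\to(Y,y)$ such that the pullback of the tangent bundle of $Y\smallsetminus\Sing Y$ is trivial.
\end{lemma}

\begin{proof}
Put $k:=\ell-\kappa_1-n$. By (B2), for a general linear map $\lambda:P\to\C^k$, the map of germs $(\ev,\lambda):\B\to Y\times\C^k$ is finite and surjective. By (B1), it is \'etale outside a proper analytic subset of $Y\times\C^k$, and over the complement of a larger proper analytic subset all discs avoid $\Sigma$.

Choose a curve germ $\eta:(\C,0)\to(Y,y)$ such that $\eta\times\C^k$ is not contained in this last subset. For general $c_0$, the preimage of the subset near $(0,c_0)\in\C\times\C^k$ lies in $\{\sigma=0\}$. After replacing $\sigma$ by a power, the pulled-back cover has a section near $(0,c_0)$. We obtain a holomorphic family of discs $F(\sigma,c,t)$ in $\B$ with
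$$F(\sigma,c,0)=\eta(\sigma),\qquad\lambda\big(\rho F(\sigma,c,\cdot)\big)=c,$$
and these discs avoid $\Sigma$ for $\sigma\ne0$. Let $V(\sigma,c):=\partial_tF(\sigma,c,0)$.

On the surface $c=c_0$, with coordinates $(\sigma,t)$, let $\T:=\mathcal Hom(F^*\Omega_Y,\O)$. This sheaf is reflexive, hence locally free, and it equals $F^*T_Y$ outside the finite set $F^{-1}(\Sigma)$. So $\omega$ takes a unit value on any local basis of $\T$. It follows that the differential of $\rho$ embeds $\T_0:=\T|_{\sigma=0}$ in $\O^n$ with colength $\kappa_1$. Moreover $\T_0\supseteq h(F)\O^n$.

Since $m\ge\nu+1$, the space $P$ surjects onto $\O^n/t^2\T_0$. Hence $P\cap t\T_0$ has dimension $k$ and surjects onto $t\T_0/t^2\T_0$. The $k$ derivatives $\partial F/\partial c_j$ are sections of $t\T$, and their images lie in $P$. They are linearly independent at $\sigma=0$, as one sees by applying $\lambda$. So they span $P\cap t\T_0$. Dividing by $t$, and renumbering, we find that
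\begin{equation}\label{e:unit}
\omega\Big(\frac{\partial V}{\partial c_1},\dots,\frac{\partial V}{\partial c_n}\Big)(\sigma,c_0)\ \text{ is a unit of }\C\{\sigma\}.
\end{equation}
For $c^1,\dots,c^n$ near $c_0$, we have
$$\omega\big(V(\sigma,c^1),\dots,V(\sigma,c^n)\big)=\frac{\det\big(\rho_*V(\sigma,c^1),\dots,\rho_*V(\sigma,c^n)\big)^r}{J(\eta(\sigma))}.$$
Differentiating the determinant in $c^1,\dots,c^n$ cannot lower its order along $\sigma=0$. By (\ref{e:unit}), this order is at most $\frac1r\ord J(\eta)$. So we can fix $c^1,\dots,c^n$ such that the left-hand side does not tend to zero with $\sigma$.

Consider the fibre product over $Y$ of the $n$ finite covers $\B\cap\lambda^{-1}(c^i)$. It contains the curve $\sigma\mapsto(F(\sigma,c^i,\cdot))_i$, and it is \'etale over $Y$ along this curve for $\sigma\neq0$. Let $\hat Y$ be the normalization of the local component containing the curve. It is finite and surjective over $(Y,y)$. The velocities at $t=0$ of the $n$ discs are sections $V_1,\dots,V_n$ of the pulled-back tangent bundle. The function $\omega(V_1,\dots,V_n)$ is holomorphic outside a set of codimension at least two, hence on $\hat Y$. It does not tend to zero along the curve, so it is a unit. Thus the $V_i$ form a frame.
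\end{proof}

\begin{lemma}\label{l:quot}
Under the same assumption, $(Y,y)\simeq(\C^n/\Gamma,0)$ for a finite group $\Gamma\subset GL_n(\C)$ acting freely over the smooth locus of $Y$.
\end{lemma}

\begin{proof}
We may assume that $\hat Y\to Y$ is Galois, with group $G$. By normality, the sections of the pulled-back tangent bundle form a free module $M$ over the local ring $(\O,\mathfrak m)$ of $\hat Y$, and $G$ acts on $M$. If $M_0$ is a $G$-stable complement of $\mathfrak mM$, then $M=\O\otimes M_0$. An element of $G$ fixing a point over the smooth locus acts trivially on the fibre of the bundle there, hence on $M_0$.

Let $G_0$ be the kernel of the action on $M_0$, and put $\tilde Y:=\hat Y/G_0$. Then $\Gamma:=G/G_0$ acts freely on $\tilde Y$ over the smooth locus of $Y$, and $M_0$ trivializes the tangent sheaf of $\tilde Y$. As $\tilde Y\to Y$ is \'etale in codimension one, $\tilde Y$ is terminal and so has rational singularities. A complex space with rational singularities and locally free tangent sheaf is smooth, by \cite{KS21}; see \cite[Theorem 6.1]{GKKP} for klt varieties. It remains to linearize the action of $\Gamma$.
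\end{proof}

\begin{lemma}\label{l:terminal}
One has $A_Y(E)\le n-1$.
\end{lemma}

\begin{proof}
Otherwise Proposition \ref{p:count} and Lemma \ref{l:quot} apply, and $\Gamma\ne1$ because $y$ is singular. By (B1), $f_1$ is a limit of discs in the smooth locus. Hence its germ at $0$ lifts to a germ $(t\,x_1(t),\dots,t\,x_n(t))$ in $\C^n$. Choose the coordinates so that some element $g\ne1$ of $\Gamma$ is diagonal, with eigenvalues $\exp(2\pi i\theta_j)$, $0<\theta_j\le1$. Consider
$$\big(t^{\theta_j}(t-\sigma)^{1-\theta_j}x_j(t)\big)_{1\le j\le n}$$
(compare \cite[\S4]{JK13}). Every $g$-invariant monomial in these expressions is holomorphic in $(\sigma,t)$. So they define a holomorphic family $\gamma_\sigma$ of arcs through $y$, with $\gamma_0=f_1$.

For small $\sigma$ we have $\gamma_\sigma\in U$. By (\ref{e:beta}), the function $\beta(\gamma_\sigma(t))$ is a power of $t$ times a unit. But $\gamma_\sigma(\sigma)$ is the image of a fixed point of $g$, so it lies in $\Sing Y$, where $\beta$ vanishes. This is a contradiction.
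\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(i) Let $f:Y\to X$ be the given morphism and $Z'$ the centre of $E$ on $Y$. By Lemma \ref{l:basic}(iii), $E$ is a Nash divisor over $f^{-1}(Z)$, hence over $Z'$.

Suppose that $Z'\subseteq\Sing Y$. Take a general point $y\in Z'$. Lemma \ref{l:basic}(iv) and Lemma \ref{l:terminal}, applied on an affine neighbourhood of $y$, give $A_Y(E)+\dim Z'\le n-1$. As $\dim Z'\ge\dim Z$, we are done.

Suppose now that $Y$ is smooth at the generic point of $Z'$. The arcs through an irreducible subvariety of a smooth variety form an irreducible set. So $Z'$ is a component of $f^{-1}(Z)$, the divisor $E$ is obtained by blowing up $Z'$, and $A_Y(E)=\codim Z'$. If $\dim Z'=\dim Z$, the generic point of $Z'$ is isolated in its fibre. By Zariski's main theorem $f$ is then an isomorphism there, contradicting $Z\subseteq\Sing X$. Hence $\codim Z'\le\codim Z-1$.

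(ii) We may assume that $X$ is affine. By \cite{BCHM}, there is a model $f:Y\to X$ as in (i) with $K_Y$ nef over $X$. Write $K_Y+\Delta_Y=f^*(K_X+\Delta)$. The negativity lemma gives $\Delta_Y\ge0$. Thus $A_{X,\Delta}(E)\le A_Y(E)$.
\end{proof}

\section{Applications and open questions}\label{S:App}

Johnson and Koll\'ar observed that a divisor $F$ over a canonical point $x$ is essential if $A_X(F)<\mld_x(X)+1$, see \cite{JK13}. We show that it is even a Nash divisor. As in \cite{FP12,dFD16}, we start from Reguera's curve selection lemma \cite{Re06}. It says that if $\N_F$ is strictly contained in an irreducible closed set $\N\subseteq X_\infty$, then there are a field $K$ and a morphism $\Spec K[[s]]\to\N$ sending the closed point to the generic point of $\N_F$, and the generic point outside $\N_F$.

\begin{prop}\label{p:converse}
Let $X$ be canonical of dimension $n\ge2$, and let $F$ be a divisor whose centre is a closed point $x$. If $A_X(F)<\mld_x(X)+1$, then $F$ is a Nash divisor over $x$.
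\end{prop}

\begin{proof}
Suppose not. With $R=K[[s,t]]$, we get a map $\Psi:\Spec R\to X$ sending $\{t=0\}$ to $x$. Its special arc $s=0$ is the generic arc of $\N_F$, and its generic arc is not in $\N_F$. Take a log resolution $W\to X$ on which the preimage of $x$ is a divisor $G\supseteq F$. Let $\omega$ generate $\O(rK_X)$ at $x$.

For each height one prime $\mathfrak p$ of $R$, the map $\Spec R_{\mathfrak p}\to X$ lifts to $W$. Let $M_{\mathfrak p}$ be the pullback of $T_W(-\log G)$ if $\mathfrak p=(t)$, and of $T_W$ otherwise. For almost all $\mathfrak p$, this is the localization of $\mathrm{Der}(\O_{X,x},R)$. So $M=\bigcap M_{\mathfrak p}$ is a reflexive $R$-module of rank $n$, hence free. Let $e_1,\dots,e_n$ be a basis. As $X$ is canonical, $\omega$ is regular on $W$, and therefore $\omega(e_1,\dots,e_n)\in R$. Its order along $t=0$ is at least $r\mld_x(X)$.

Let $z_1,\dots,z_n$ be \'etale coordinates on $W$ at a general point of $F=\{z_1=0\}$. On the special arc, $z_1=c_1t+\cdots$ and $z_j=c_j+\cdots$ for $j\ge2$, where $c_1,\dots,c_n\in K$ are algebraically independent. Choose $\C$-derivations $\partial_j$ of $K$ dual to the $c_j$, and let them act on the coefficients of series in $R$. Then $\partial_1\Psi,\dots,\partial_n\Psi$ and $\partial_s\Psi$ belong to $M$. On $s=0$, the $\partial_j\Psi$ form a basis of the logarithmic tangent bundle. So $\omega(\partial_1\Psi,\dots,\partial_n\Psi)$ has order $rA_X(F)$ there.

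If $\delta\in R$ is the determinant of the $\partial_j\Psi$ in the basis $(e_j)$, we obtain
$$A_X(F)\ge\ord_t\delta(0,t)+\mld_x(X).$$
Hence $\delta$ is a unit, and $\partial_s\Psi=\sum a_j\partial_j\Psi$ with $a_j\in R$. Let $0\neq b\in\O_{X,x}$, and write $\Psi^*b=\sum b_k(t)s^k$. The last equation shows, by induction on $k$, that every $b_k$ is divisible by $t^{\ord_F(b)}$. So the generic arc of $\Psi$ defines the valuation $\ord_F$. Its lift to $W$ then has origin on $F$, and it lies in $\N_F$, a contradiction.
\end{proof}

\begin{cor}\label{c:cDV}
Let $x$ be a singular point of an $n$-dimensional canonical variety $X$, with $\mld_x(X)>n-2$. Then the Nash divisors over $x$ are exactly the divisors $E$ with centre $x$ and $A_X(E)\le n-1$. In particular:

{\rm (i)} the Nash valuations of a terminal threefold singularity are the divisors over the singular point whose discrepancy $A_X(E)-1$ is at most $1$;

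{\rm (ii)} the Nash divisors over a compound Du Val point of any dimension are the divisors computing its minimal log discrepancy.
\end{cor}

\begin{proof}
Combine Theorem \ref{t:main} and Proposition \ref{p:converse}. In case (i), $\mld_x(X)>1$ by definition. In case (ii), the point is canonical and $\mld_x(X)=n-1$, see \cite{IR13}.
\end{proof}

Theorem \ref{t:main} also has a consequence whose statement does not involve arcs.

\begin{cor}\label{c:val}
Let $x$ be a singular point of $X$, where $(X,\Delta)$ is an $n$-dimensional log pair. For every divisor $F$ with centre $x$, there is a divisor $E$ with centre $x$ such that
$$\ord_E\le\ord_F\ \text{ on }\O_{X,x}\qquad\text{and}\qquad A_{X,\Delta}(E)\le n-1 .$$
In particular, $\mld_x(X,\Delta)\le n-1$.
\end{cor}

\begin{proof}
By Lemma \ref{l:basic}(i), $\N_F\subseteq\N_E$ for a Nash divisor $E$ over $x$. This inclusion gives the first inequality, and Theorem \ref{t:main} gives the second.
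\end{proof}

Our two numerical conditions do not determine the Nash divisors when $\mld_x(X)\le n-2$.

\begin{question}
Let $x$ be a terminal point. Is there a birational criterion deciding which divisors with $\mld_x(X)+1\le A_X(E)\le n-1$ are Nash divisors over $x$?
\end{question}

Shokurov's conjecture also predicts that a singular point with $\mld_x(X)=n-1$ is compound Du Val, see \cite{IR13}. We have not proved this. It suggests the following converse to Corollary \ref{c:cDV}(ii).

\begin{question}
Suppose that every Nash divisor over a canonical point has log discrepancy $n-1$. Must the point be compound Du Val?
\end{question}

\end{document}
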